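\documentclass[a4paper,reqno,oneside]{amsart}

\usepackage[totalwidth=13cm,totalheight=22cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\RP}{\R\mathrm P}
\newcommand{\ph}{\varphi}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf 1}
\newcommand{\En}{\mathcal E}
\newcommand{\Li}{\mathcal L}
\newcommand{\Ch}{\mathcal C}
\newcommand{\ncr}[1]{\|#1\|_{cr}}

\begin{document}

\title[Natural extensions with quadratic dilatation]{Conformally natural extensions with quadratic maximal dilatation}
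\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We correct the minimal Lagrangian extension of a quasisymmetric homeomorphism $\ph$ of the circle to a conformally natural, real-analytic extension whose hyperbolic Lipschitz constant is at most $1+C\ncr{\ph}$. Its maximal dilatation is at most quadratic in the extremal dilatation $K_e(\ph)$, while those of the Douady--Earle and minimal Lagrangian extensions admit no polynomial bound. We also prove that $K_e\leq K_q(1+C\log K_q)$, where $K_q$ is the distortion of moduli of quadrilaterals. Pseudo-Anosov maps show that neither the exponent two nor the logarithm can be improved. It follows that the inclusion of any Teichm\"uller space in the universal one contracts distances by at most a factor two, up to a universal additive constant, and that it exactly halves the translation length of a pseudo-Anosov map.
\end{abstract}

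\maketitle

\section{Introduction}

By a theorem of Beurling and Ahlfors (\cite{BA}), every quasisymmetric homeomorphism $\ph$ of $\RP^1=\partial\Hyp^2$ has a quasiconformal extension $f:\Hyp^2\to\Hyp^2$. In Teichm\"uller theory one asks two things of such an extension. Its maximal dilatation $K(f)$ should not be much larger than the least possible value, the \emph{extremal dilatation} $K_e(\ph)$. It should also be \emph{conformally natural}: the extension of $A\circ\ph\circ B$ should be $A\circ f\circ B$ for all $A,B\in\PSL_2(\R)$. This paper studies how far the two requirements are compatible.

\subsection*{Conformally natural extensions}

The main conformally natural extensions are the Douady--Earle extension (\cite{DE}), the harmonic extension (\cite{Mar,BH}) and the minimal Lagrangian extension $f_\ph$ (\cite{BS}). For the last one, Seppi proved in \cite{Sep1} that
\begin{equation}\label{eq seppi}
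\log K(f_\ph)\leq C\ncr{\ph}~,
\end{equation}
where $\ncr{\ph}$ is the cross-ratio norm. Hu and Muzician had proved the same inequality for the Douady--Earle extension (\cite{HM}). In terms of $K_e(\ph)$ these bounds are exponential. The explicit bounds recently found for the harmonic extension by Martin and Yao (\cite{MY}) are larger still.

For the first and the third extension no polynomial bound is possible. The simple earthquake of weight $\tau$ has extremal dilatation of order $\tau^2$, whereas the dilatations of its Douady--Earle extension (\cite{HM}) and of its minimal Lagrangian extension (\cite{Sep2}) grow exponentially in $\tau$. One may wonder whether such a loss is the price of naturality. Our first result shows that it is not. To state it, let
$$K_q(\ph)=\sup_Q\frac{M(\ph(Q))}{M(Q)}\leq K_e(\ph)~,$$
where $M(Q)$ is the conformal modulus of the quadrilateral obtained by marking a quadruple $Q$ of points on the boundary of $\Hyp^2$.

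\begin{thmx}\label{thm A}
There are universal constants $C,C'$ and a conformally natural operator which extends each quasisymmetric homeomorphism $\ph$ to a real-analytic diffeomorphism $E_\ph:\Hyp^2\to\Hyp^2$, such that:
\begin{enumerate}
\item $E_{\ph^{-1}}=(E_\ph)^{-1}$;
\item $E_\ph$ is $(1+C\ncr{\ph})$-Lipschitz for the hyperbolic metric;
\item if $\ph_n\to\ph$ pointwise and $K_e(\ph_n\circ\ph^{-1})\to1$, then $E_{\ph_n}\to E_\ph$ uniformly on compact sets.
\end{enumerate}
In particular,
$$K(E_\ph)\leq(1+C\ncr{\ph})(1+C\ncr{\ph^{-1}})\leq C'K_q(\ph)^2\leq C'K_e(\ph)^2~.$$
\end{thmx}

Thus the boundary value of a $K$-quasiconformal map has a canonical extension which is $O(K)$-bi-Lipschitz. Bi-Lipschitz extensions with a polynomial bound of unspecified degree can be obtained by subdividing a Teichm\"uller geodesic, but they depend on choices. See \cite{Mat} for a survey of bi-Lipschitz extensions.

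\subsection*{Extremal dilatation and moduli of quadrilaterals}

If naturality is dropped, one can do better than $K_q(\ph)^2$. It was asked for a long time whether $K_e=K_q$. Anderson and Hinkkanen gave a counterexample (\cite{AH}), and the cases of equality were then studied by Wu, Strebel and others (\cite{Wu,Str2,CY}). The only earlier upper bound for $K_e$ in terms of large $K_q$ that we know of is the exponential one given by the Beurling--Ahlfors extension (\cite{BA,Lehtinen}). We find the true order of growth.

\begin{thmx}\label{thm B}
There is a universal constant $C$ such that every quasisymmetric homeomorphism $\ph$ satisfies
$$K_q(\ph)\leq K_e(\ph)\leq K_q(\ph)\left(1+C\log K_q(\ph)\right)~.$$
\end{thmx}

\subsection*{A family of examples}

One family shows that both theorems are sharp. If $\ph$ conjugates a Fuchsian group $\Gamma$ to a Fuchsian group, let $K_\Gamma(\ph)$ be the least maximal dilatation of an extension which is equivariant for this conjugation. We write $X\asymp Y$ if $X/Y$ lies between two positive constants.

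\begin{thmx}\label{thm C}
Let $\ph$ be the boundary value of a lift of a pseudo-Anosov homeomorphism, with stretch factor $\lambda>1$, of a closed oriented surface $\Hyp^2/\Gamma$. Then for $n\geq1$, with constants independent of $n$,
$$\ncr{\ph^n}\asymp K_q(\ph^n)\asymp\lambda^n~,\qquad K_e(\ph^n)\asymp n\lambda^n~,\qquad K_\Gamma(\ph^n)\asymp\lambda^{2n}~.$$
\end{thmx}

The last estimate is classical and is included for comparison. Since conformally natural extensions are equivariant, we obtain:

\begin{corx}\label{cor D}
There are $c>0$ and quasisymmetric homeomorphisms $\ph_n$, with $K_q(\ph_n)\to+\infty$, such that
$$K_e(\ph_n)\geq c\,K_q(\ph_n)\log K_q(\ph_n)$$
and such that every conformally natural quasiconformal extension operator $E'$ satisfies
$$K(E'_{\ph_n})\geq c\,K_q(\ph_n)^2\qquad\text{and}\qquad K(E'_{\ph_n})\geq c\left(\frac{K_e(\ph_n)}{\log K_e(\ph_n)}\right)^2~.$$
\end{corx}

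So, as functions of $K_q$, the bounds of Theorems \ref{thm A} and \ref{thm B} are optimal up to the constants. As a function of $K_e$, the bound of Theorem \ref{thm A} has the optimal exponent. We do not know whether a logarithmic factor can be gained there, and we make no attempt to compute the constants.

\subsection*{Applications to Teichm\"uller spaces}

The Teichm\"uller space $T(\Gamma)$ of a Fuchsian group lies in the universal Teichm\"uller space. It therefore carries its own Teichm\"uller distance $d_\Gamma$ and the restriction $d_U\leq d_\Gamma$ of the universal one. The classical comparison between them has a factor $3$ (see \cite[Section V.4]{Lehto}), and McMullen proved that for closed surfaces the inclusion is strictly contracting (\cite{McM}). We determine the worst contraction at large scale.

\begin{corx}\label{cor E}
There is a universal constant $C$ such that, for every Fuchsian group $\Gamma$,
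$$d_U\leq d_\Gamma\leq 2d_U+C\qquad\text{on }T(\Gamma)~.$$
The factor $2$ is optimal for every closed surface. More precisely, in the setting of Theorem \ref{thm C},
$$d_\Gamma(\mathrm{id},\ph^n)=n\log\lambda+O(1)~,\qquad d_U(\mathrm{id},\ph^n)=\frac n2\log\lambda+\frac12\log n+O(1)~.$$
\end{corx}

Finally, the new extension has the best possible order of growth on the examples of \cite{HM,Sep2}.

\begin{corx}\label{cor F}
If $\ph_\tau$ is the simple earthquake of weight $\tau\geq0$, then
$$K(E_{\ph_\tau})\asymp K_e(\ph_\tau)\asymp(1+\tau)^2~.$$
\end{corx}

\subsection*{Discussion of the techniques}

The differential of $f_\ph$ is described by a Codazzi tensor $b$. This tensor can be exponentially large at some points, but we show that its average on every unit ball is at most linear in $\ncr{\ph}$. For closed surfaces, the total integral of $\tr b$ was estimated by Bonsante, Seppi and Tamburelli (\cite{BST}). We then widen the regions where $b$ is large, by deforming the hyperbolic metric with the tensor $\one+tb$, for $t$ of order $1/\ncr{\ph}$. This is the \emph{smooth grafting} of Bonsante, Mondello and Schlenker (\cite{BMS}). For such $t$ the grafted plane is uniformly bi-Lipschitz to $\Hyp^2$, in analogy with the comparison between the Thurston and Poincar\'e metrics for small bending (see \cite{EM}). The extension $E_\ph$ is $f_\ph$, read as a map between two grafted planes.

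For Theorem \ref{thm B} we straighten the trajectories of the quadratic differential of a Teichm\"uller map to a measured lamination, as in \cite{HS,SS}. We estimate the area of the differential by an integral over pairs of leaves. Each pair of leaves determines a quadrilateral, and the logarithm comes from a harmonic sum along chains of leaves.

The proof of Theorem \ref{thm C} compares the Liouville measure with the two invariant laminations, in the language of Bonahon's geodesic currents (\cite{Bon}). The upper bound for $K_e(\ph^n)$ then comes from Theorem \ref{thm B}. The lower bound uses the quasi-invariance of the Dirichlet integral, an idea which goes back to \cite{BA}.

\subsection*{Organization of the paper}

Section \ref{sec prel} fixes the notation and states the known results we use. Theorems \ref{thm A}, \ref{thm B} and \ref{thm C} are proved in Sections \ref{sec A}, \ref{sec B} and \ref{sec C} respectively. The corollaries are derived in Section \ref{sec concl}.

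\section{Preliminaries}\label{sec prel}

We denote by $g$, $d$ and $dA$ the metric, the distance and the area form of $\Hyp^2$, and by $B(z,r)$ its closed balls. Homeomorphisms preserve the orientation. We write $X\lesssim Y$ for $X\leq CY$. The implicit constants are universal, except in the statements about pseudo-Anosov maps.

\subsection*{Quadruples and moduli}

Let $Q=(x_1,x_2,x_3,x_4)$ be a positively ordered quadruple in $\RP^1$, and put $Q^*=(x_2,x_3,x_4,x_1)$. The \emph{box} of $Q$ is the set of geodesics joining the open arcs $(x_1,x_2)$ and $(x_3,x_4)$. Let $M(Q)$ be the modulus of the family of all curves in $\Hyp^2$ joining these arcs, and let $\delta(Q)$ be the distance between the geodesics $x_1x_2$ and $x_3x_4$. The cross-ratio of $Q$ and the Liouville measure of its box are
$$cr(Q)=\frac{(x_4-x_1)(x_3-x_2)}{(x_2-x_1)(x_3-x_4)}~,\qquad\Li(Q)=\int_{(x_1,x_2)}\int_{(x_3,x_4)}\frac{dx\,dy}{(x-y)^2}~.$$
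We have $M(Q)M(Q^*)=1=cr(Q)cr(Q^*)$. Computing with $Q=(-1,1,e^\delta,-e^\delta)$ gives
$$cr(Q)=-\sinh^2\frac{\delta(Q)}2~,\qquad\Li(Q)=2\log\cosh\frac{\delta(Q^*)}2~.$$
Moreover $M(Q)=\mu(\delta(Q))$ for a decreasing diffeomorphism $\mu$ of $(0,+\infty)$, with $\mu(\delta)\sim\pi/\delta$ as $\delta\to+\infty$ and $\mu(\delta)\sim(2/\pi)\log(1/\delta)$ as $\delta\to0$ (see \cite[Chapter II]{LV}). Hence
\begin{equation}\label{eq mu}
\mu(\delta)\asymp\log\left(1+\frac1\delta\right)~,\qquad 1+M(Q)\asymp1+\Li(Q)\asymp1+\delta(Q^*)~.
\end{equation}

\subsection*{Quasisymmetric homeomorphisms}

A homeomorphism $\ph$ of $\RP^1$ is \emph{quasisymmetric} when its cross-ratio norm
$$\ncr{\ph}=\sup_{cr(Q)=-1}\big|\log|cr(\ph(Q))|\big|$$
is finite. Replacing $Q$ by $Q^*$ shows that $K_q(\ph^{-1})=K_q(\ph)$. As a function of $M(Q)\geq1$, the quantity $-\log|cr(Q)|$ is smooth, vanishes at $1$ and grows linearly. Therefore
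\begin{equation}\label{eq cr Kq}
\ncr{\ph}+\ncr{\ph^{-1}}\lesssim K_q(\ph)-1~.
\end{equation}
We let $\ph$ act on geodesics through their endpoints. For disjoint geodesics $\ell,\ell'$ with no common endpoint,
\begin{equation}\label{eq Kq geod}
K_q(\ph)^{-1}\leq\frac{\mu(d(\ph\ell,\ph\ell'))}{\mu(d(\ell,\ell'))}\leq K_q(\ph)~.
\end{equation}

The \emph{universal Teichm\"uller space} consists of the quasisymmetric homeomorphisms up to post-composition with $\PSL_2(\R)$, with distance $d_U(\ph_1,\ph_2)=\frac12\log K_e(\ph_2\ph_1^{-1})$. Those which conjugate $\Gamma$ to a Fuchsian group form $T(\Gamma)$, and $d_\Gamma(\ph_1,\ph_2)=\frac12\log K_{\Gamma_1}(\ph_2\ph_1^{-1})$, where $\Gamma_1=\ph_1\Gamma\ph_1^{-1}$.

\subsection*{Minimal Lagrangian extensions}

A diffeomorphism $f$ of $\Hyp^2$ is \emph{minimal Lagrangian} when it preserves area and has minimal graph in $\Hyp^2\times\Hyp^2$. Equivalently, $f^*g=g(b\cdot,b\cdot)$ for a positive definite self-adjoint tensor $b$ with $\det b=1$ which satisfies the Codazzi equation $d^\nabla b=0$. For every invertible Codazzi tensor $a$, the metric $g(a\cdot,a\cdot)$ has Levi-Civita connection $a^{-1}\nabla a$ and curvature $-1/\det a$. See \cite{Lab,BS} for these facts. Minimal surfaces in $\Hyp^2\times\Hyp^2$ are real-analytic, hence so are $f$ and $b$.

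\begin{theorem}[\cite{BS,Sep1}]\label{thm ML}
Every quasisymmetric homeomorphism $\ph$ has a unique quasiconformal minimal Lagrangian extension $f_\ph$, and $\log K(f_\ph)\lesssim\ncr{\ph}$.
\end{theorem}

By uniqueness, $f_\ph$ is conformally natural and $f_{\ph^{-1}}=f_\ph^{-1}$. Since it preserves area, $f_\ph$ is $\sqrt{K(f_\ph)}$-bi-Lipschitz.

\subsection*{Quadratic differentials and measured laminations}

A \emph{measured lamination} is a locally finite Borel measure on the space of geodesics of $\Hyp^2$ whose support consists of pairwise disjoint geodesics, called \emph{leaves}. We call it \emph{diffuse} if, for each $x\in\RP^1$, the geodesics ending at $x$ have measure zero.

Let $q\neq0$ be a holomorphic quadratic differential on $\Hyp^2$ with $\|q\|=\int|q|<+\infty$. The set of its horizontal trajectories carries the transverse measure $|\mathrm{Im}\sqrt q|$. The vertical trajectories are the horizontal trajectories of $-q$.

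\begin{theorem}[{\cite[Sections 14 and 19]{Str1}, \cite{HS}}]\label{thm traj}
All but countably many horizontal trajectories of $q$ are simple arcs converging to two distinct points of $\RP^1$. Replacing each by the geodesic with the same endpoints pushes the transverse measure forward to a diffuse measured lamination $\nu_q$. A horizontal and a vertical trajectory meet at most once.
\end{theorem}

A quasiconformal map of $\Hyp^2$ is a \emph{Teichm\"uller map} if it has the form $(x,y)\mapsto(Kx,y)$, with $K\geq1$, in the natural coordinates of two such differentials $q$ and $q'$. Its boundary value $\ph$ then satisfies
\begin{equation}\label{eq Teich}
\nu_{q'}=\ph_*\nu_q~,\qquad K_e(\ph)\leq K=\|q'\|/\|q\|~.
\end{equation}
Strebel's frame mapping criterion and Lakic's theorem on the density of Strebel points give the following.

\begin{theorem}[{\cite{Lak}, \cite[Chapter 4]{GL}}]\label{thm dense}
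Boundary values of Teichm\"uller maps are dense in the universal Teichm\"uller space.
\end{theorem}

\section{Correcting minimal Lagrangian extensions}\label{sec A}

In this section $\ph$ is quasisymmetric, $f=f_\ph$, and $b$ is the Codazzi tensor of $f$. The bundle map $R=df\circ b^{-1}:T\Hyp^2\to f^*T\Hyp^2$ is an orientation-preserving isometry on each fibre. It is parallel, because the Levi-Civita connection of $f^*g$ is $b^{-1}\nabla b$.

\subsection*{Images of geodesic rays}

\begin{lemma}\label{lemma ray}
Let $\gamma$ be a unit speed geodesic with $\gamma(0)=z$. Let $H$ be the open half-plane whose boundary passes through $f(z)$ with inward normal $R\gamma'(0)$. Then for every $s>0$,
$$f(\gamma(s))\in H\qquad\text{and}\qquad\int_0^s g(b\gamma',\gamma')\leq d(f(z),f(\gamma(s)))~.$$
\end{lemma}

\begin{proof}
We use the hyperboloid model in $\R^{2,1}$. Put $c=f\circ\gamma$ and $V=R\gamma'$, and complete $V$ to an oriented orthonormal frame $(V,W)$. This frame is parallel along $c$, so
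$$c'=\alpha V+\beta W~,\qquad V'=\alpha c~,\qquad W'=\beta c~,$$
with $\alpha=g(b\gamma',\gamma')>0$. Let $x,v,w$ be the scalar products of $c,V,W$ with the fixed vector $V(0)$. Then
$$x'=\alpha v+\beta w~,\qquad v'=\alpha x~,\qquad x^2=v^2+w^2-1~,$$
and $(x,v,w)=(0,1,0)$ at $s=0$. In particular $x'(0)>0$. On the maximal interval $(0,s_0)$ where $x>0$, the function $v$ increases and $x\geq\sqrt{v^2-1}$. Hence $x$ cannot vanish at $s_0$, and $s_0=+\infty$. This is the first claim.

Moreover $(\operatorname{arccosh}v)'=\alpha x/\sqrt{v^2-1}\geq\alpha$, so
$$\int_0^s\alpha\leq\operatorname{arccosh}v(s)\leq\operatorname{arcsinh}x(s)=d(c(s),\partial H)\leq d(c(s),c(0))~.\qedhere$$
\end{proof}

Pass to the disc model, and normalize so that $z=f(z)=0$ and $R$ is the identity at $0$. Letting $s\to+\infty$ in Lemma \ref{lemma ray}, we find that the angular distance satisfies
\begin{equation}\label{eq angle}
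\angle(p,\ph(p))\leq\pi/2\qquad\text{for every }p\in\partial\D~.
\end{equation}
Thus $\ph$ has a lift to $\R$ which moves points by at most $\pi/2$. If $\omega_z(I)\in[0,2\pi]$ denotes the visual angle of an arc $I$ seen from $z$, it follows that
\begin{equation}\label{eq visual}
|\omega_{f(z)}(\ph(I))-\omega_z(I)|\leq\pi\qquad\text{for all }z\text{ and }I~.
\end{equation}

\subsection*{A linear bound on average}

\begin{lemma}\label{lemma coarse}
If $d(z,z')\leq1$, then $d(f(z),f(z'))\lesssim1+\ncr{\ph}$.
\end{lemma}

\begin{proof}
Put $N=\ncr{\ph}$ and normalize at $z$ as in \eqref{eq angle}.

Consider first four points of $\partial\D$ at mutual angular distances at least $\pi/8$. We claim that the absolute value of the cross-ratio of their images, in any order, is at least $e^{-C(1+N)}$. Indeed, in suitable projective coordinates the points are $0,x,1,\infty$, where $2^{-n}\leq x\leq1-2^{-n}$ for a universal $n$, and $\ph$ fixes $0,1,\infty$. The quadruples $(0,s,2s,\infty)$ have cross-ratio $-1$, so $\ph(2s)\leq(1+e^N)\ph(s)$. Thus $\ph(x)\geq(1+e^N)^{-n}$. The same bound holds for $1-\ph(x)$, and the claim follows.

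Next we show that
\begin{equation}\label{eq arc}
\angle(p,p')=\pi/8\quad\Longrightarrow\quad|\ph(p)-\ph(p')|\gtrsim e^{-C(1+N)}~.
\end{equation}
We may assume $\angle(\ph(p),\ph(p'))\leq\pi/8$. Let $r,r'$ be the two points at angular distance $\pi/4$ from $-\ph(p)$. By \eqref{eq angle}, they are at angular distance at least $\pi/4$ from $p$, and their images are at angular distance at least $\pi/4$ from $\ph(p)$. So the claim applies to $p,p',r,r'$ and gives
$$e^{-C(1+N)}\leq\frac{|\ph(p)-\ph(p')|\,|\ph(r)-\ph(r')|}{|\ph(p)-\ph(r)|\,|\ph(p')-\ph(r')|}\lesssim|\ph(p)-\ph(p')|~.$$

Finally, let $D=d(0,f(z'))$. Let $J$ be the arc of visual angle $3\pi/2$ from $f(z')$ which is centred at the direction pointing away from $0$. Then $\omega_0(J)\lesssim e^{-D}$. By \eqref{eq visual}, $\omega_{z'}(\ph^{-1}J)\geq\pi/2$. Since $d(0,z')\leq1$, we get $\omega_0(\ph^{-1}J)\geq\pi/(2e)>\pi/8$. Now \eqref{eq arc} gives $e^{-D}\gtrsim e^{-C(1+N)}$.
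\end{proof}

\begin{prop}\label{prop average}
For every $z\in\Hyp^2$,
$$\int_{B(z,2)}\tr b\;dA\lesssim1+\ncr{\ph}~.$$
\end{prop}

\begin{proof}
The integral of $g(be,e)$ over the unit vectors $e$ at a point equals $\pi\tr b$. The geodesic flow preserves the volume of $T^1\Hyp^2$, and at each time $s\in[0,1]$ the image of $T^1B(z,3)$ contains $T^1B(z,2)$. Hence, if $\gamma_e$ is the geodesic with initial velocity $e$,
$$\pi\int_{B(z,2)}\tr b\;dA\leq\int_{T^1B(z,3)}\int_0^1g(b\gamma_e'(s),\gamma_e'(s))\,ds\,de~.$$
Lemmas \ref{lemma ray} and \ref{lemma coarse} bound the inner integral.
\end{proof}

\subsection*{Uniformizing the grafted metric}

We will apply the next statement to a smooth grafting of $\Hyp^2$. Its constants do not depend on the bi-Lipschitz constant between $\hat g$ and $g$.

\begin{prop}\label{prop unif}
Let $\hat g\geq g$ be a real-analytic metric on $\Hyp^2$, bi-Lipschitz to $g$, with curvature in $[-1,0]$. Suppose that every hyperbolic ball $B(z,2)$ has $\hat g$-area at most $A_0$. Let $F:(\Hyp^2,\hat g)\to(\Hyp^2,g)$ be a conformal diffeomorphism, and let $\psi$ be its boundary value. Then
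$$C^{-1}\hat g\leq F^*g\leq\hat g\qquad\text{and}\qquad\ncr{\psi}\leq C~,$$
where $C$ depends only on $A_0$.
\end{prop}

Such an $F$ exists by the measurable Riemann mapping theorem. It is real-analytic, quasiconformal for $g$, and unique up to post-composition with $\PSL_2(\R)$.

\begin{proof}
In this proof constants may depend on $A_0$. The metric $\hat g$ is complete with curvature at least $-1$, so $F^*g\leq\hat g$ by the Schwarz lemma of Ahlfors and Yau (\cite{Yau}). Let $\hat d$ and $d\hat A$ be the distance and the area form of $\hat g$.

\emph{Step 1: diameters.} A $\hat g$-ball of radius $1$ centred in $B(z,1)$ is contained in $B(z,2)$. Its $\hat g$-area is at least $\pi$, because the curvature is nonpositive. Suppose that $B(z,1)$ contains a point at $\hat g$-distance at least $2n$ from $z$. Being connected, it contains points at $\hat g$-distances $0,2,\dots,2n$ from $z$, and so $(n+1)\pi\leq A_0$. Therefore $B(z,1)$ lies in the open $\hat g$-ball about $z$ of a fixed radius $r_0$, and
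\begin{equation}\label{eq qi}
d\leq\hat d\leq r_0(d+1)~.
\end{equation}

\emph{Step 2: the image of a unit ball is not small.} Fix $z$, take the disc $\D$ as the target of $F$, and normalize $F(z)=0$. Let $(r,\theta)$ be hyperbolic polar coordinates at $z$, and consider the family of rays $\{r\geq1,\ \theta=\mathrm{const}\}$. Let $\rho\geq0$ have integral at least $1$ on each ray, with respect to $\hat g$-length. Since $\hat g\geq g$, the ratio of the two length elements is at most $d\hat A/dA$. Thus
$$2\pi\leq\int_{r\geq1}\frac{\rho}{\sinh r}\,d\hat A\leq\left(\int\rho^2\,d\hat A\right)^{1/2}\left(\int_{r\geq1}\frac{d\hat A}{\sinh^2r}\right)^{1/2}~.$$
The annulus $\{n\leq r\leq n+1\}$ is covered by $O(e^n)$ balls of radius $2$, so the last integral is bounded. Hence the family has $\hat g$-modulus bounded from below. If $|F|\leq\epsilon$ on $B(z,1)$, the images of the rays cross the annulus $\{\epsilon<|\zeta|<1\}$, and the modulus is at most $2\pi/\log(1/\epsilon)$. We conclude that $|F(z')|\geq c_0$ for some $z'\in B(z,1)$ and a constant $c_0>0$.

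\emph{Step 3: the conformal factor.} Write $\hat g=e^{2u}F^*|d\zeta|^2$. The Schwarz lemma gives $u\geq\log2$. Moreover $\Delta_{\hat g}u$ is the opposite of the curvature, so it lies in $[0,1]$. Thus $u$ is a positive solution of $\Delta_{\hat g}u=Vu$ with $0\leq V\leq1/\log2$. The $\hat g$-geodesic from $z$ to $z'$ has length less than $r_0$, so it contains a point where $e^{-u}\geq c_0/r_0$.

By Rauch's comparison theorem, in normal coordinates at $z$ the metric $\hat g$ is uniformly comparable to the Euclidean metric on the ball of radius $4r_0$. The Harnack inequality for divergence form equations with bounded coefficients (\cite[Theorem 8.20]{GT}) now gives $u(z)\lesssim\log(r_0/c_0)$. At the point $z$ we have $F^*g=4e^{-2u}\hat g$, and therefore $F^*g\geq C^{-1}\hat g$. This holds at every point, since $F^*g$ does not depend on the normalization.

Together with \eqref{eq qi}, this shows that $F$ is a quasi-isometry of $(\Hyp^2,g)$ with constants depending only on $A_0$. The boundary value of a quasi-isometry has cross-ratio norm bounded in terms of its constants, by the Morse lemma.
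\end{proof}

\subsection*{Definition of the extension}

Let
$$t=t(\ph)=\frac{\max\{0,\ncr{\ph}-1\}}{(1+\ncr{\ph})^2}~,\qquad g_\ph=g\big((\one+tb)\cdot,(\one+tb)\cdot\big)~.$$
The tensor $\one+tb$ is Codazzi and bounded, and $g_\ph\geq g$. Its determinant is $1+t\tr b+t^2\geq1$, so $g_\ph$ has curvature in $[-1,0)$. Since $t(1+\ncr{\ph})\leq1$, Proposition \ref{prop average} bounds the $g_\ph$-area of $B(z,2)$ by a universal constant. Let $F$ and $\psi$ be as in Proposition \ref{prop unif} for $\hat g=g_\ph$.

\begin{defi}
We set
$$P_\ph=f_\psi^{-1}\circ F\qquad\text{and}\qquad E_\ph=P_{\ph^{-1}}\circ f_\ph\circ P_\ph^{-1}~.$$
\end{defi}

By the naturality of $f_\psi$, the map $P_\ph$ does not depend on the choice of $F$. It is a real-analytic diffeomorphism whose boundary value is the identity, and $P_\ph=\mathrm{id}$ if $t=0$. By Theorem \ref{thm ML}, $f_\psi$ is bi-Lipschitz with a universal constant. Hence
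\begin{equation}\label{eq P}
P_\ph^*g\asymp g_\ph~.
\end{equation}

\subsection*{Computing the Lipschitz constant}

\begin{proof}[Proof of Theorem \ref{thm A}]
The map $E_\ph$ is a real-analytic extension of $\ph$, and (1) holds by definition. For $A,B\in\PSL_2(\R)$ we have $g_{A\ph B}=B^*g_\ph$. Hence $P_{A\ph B}=B^{-1}P_\ph B$, and $E_{A\ph B}=AE_\ph B$.

Let us prove (2). Put $t=t(\ph)$ and $t'=t(\ph^{-1})$, both in $[0,1]$. The Codazzi tensor of $f^{-1}$ is $df\circ b^{-1}\circ df^{-1}$, so
$$f^*g_{\ph^{-1}}=g\big((b+t'\one)\cdot,(b+t'\one)\cdot\big)~.$$
By \eqref{eq P}, the Lipschitz constant of $E_\ph$ is at most a universal multiple of
$$\sup_\eta\frac{\eta+t'}{1+t\eta}~,$$
where $\eta$ ranges over the eigenvalues of $b$ at all points. If $\ncr{\ph}\geq2$, this supremum is at most $1/t\leq3(1+\ncr{\ph})$. If $\ncr{\ph}\leq2$, it is at most $1+\sqrt{K(f)}\lesssim1$. This proves (2) when $\ncr{\ph}$ is bounded away from zero. If $\ncr{\ph}$ is small enough, then $t=t'=0$, by \eqref{eq cr Kq} and $K_q(\ph)\leq K(f)$. In that case $E_\ph=f$ has Lipschitz constant $\sqrt{K(f)}\leq1+C\ncr{\ph}$. The bounds on $K(E_\ph)$ follow from (1), (2) and \eqref{eq cr Kq}.

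It remains to prove (3). The ratio $M(\ph_n(Q))/M(\ph(Q))$ tends to $1$ uniformly in $Q$, so $\ncr{\ph_n}\to\ncr{\ph}$. Put $\chi_n=\ph_n\ph^{-1}$. The maps $\chi_n^{\pm1}$ send quadruples of cross-ratio $-1$ to quadruples of cross-ratio $-1+o(1)$, uniformly. Since $\ph_n^{-1}=\ph^{-1}\chi_n^{-1}$ and $\ph^{-1}=\ph_n^{-1}\chi_n$, the equicontinuity of normalized $K$-quasiconformal maps gives $\ncr{\ph_n^{-1}}\to\ncr{\ph^{-1}}$. Thus $t(\ph_n^{\pm1})\to t(\ph^{\pm1})$.

Next, if $\theta_n\to\theta$ is a pointwise convergent sequence of quasisymmetric homeomorphisms with bounded norms, then $f_{\theta_n}\to f_\theta$ smoothly on compact sets. Indeed, parameterize the graph of $f_{\theta_n}$ conformally by $(k_n,h_n):\Hyp^2\to\Hyp^2\times\Hyp^2$, where $k_n$ fixes three boundary points. The maps $k_n,h_n$ are harmonic and uniformly quasiconformal. Along subsequences they converge uniformly on the closed disc, hence smoothly on compact sets, to harmonic homeomorphisms $k,h$. These are diffeomorphisms by the Lewy--Heinz theorem. Then $hk^{-1}$ is a quasiconformal minimal Lagrangian extension of $\theta$, so it equals $f_\theta$.

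It follows that the Beltrami coefficients of the metrics $g_{\ph_n}$ converge pointwise, with norms bounded away from $1$. The normalized uniformizing maps $F_n$ therefore converge to $F$ uniformly on the closed disc. Applying the previous paragraph to their boundary values gives $P_{\ph_n}\to P_\ph$. The same holds for the inverses $\ph_n^{-1}$, and (3) follows.
\end{proof}

\section{Estimating the extremal dilatation}\label{sec B}

\subsection*{The energy of a measured lamination}

For a geodesic $\ell$, let $N(\ell)$ be its closed $1$-neighbourhood. For a measured lamination $\nu$, put $m_\nu(z)=\nu\{\ell:z\in N(\ell)\}$ and
$$\En(\nu)=\int_{\Hyp^2}m_\nu^2\,dA=\iint\mathrm{Area}\big(N(\ell)\cap N(\ell')\big)\,d\nu(\ell)\,d\nu(\ell')~.$$

\begin{lemma}\label{lemma kernel}
Let $\ell,\ell'$ be geodesics at distance $\delta>0$. Then $\mathrm{Area}(N(\ell)\cap N(\ell'))\lesssim\mu(\delta)$. If $\delta\leq1$, then also $\mathrm{Area}(N(\ell)\cap N(\ell'))\gtrsim\mu(\delta)$.
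\end{lemma}

\begin{proof}
Parameterize $\ell$ by arclength from the foot of the common perpendicular, so that $\sinh d(\ell(s),\ell')=\sinh\delta\cosh s$. The intersection projects orthogonally into the part of $\ell$ within distance $2$ of $\ell'$, whose length is $\lesssim\log(1+1/\delta)$.

If $\delta\leq1$, the part of $\ell$ within distance $3/2$ of $\ell'$ has length $\gtrsim\log(1+1/\delta)$. For each of its points, the ball of radius $1/4$ about the midpoint of the shortest segment to $\ell'$ lies in the intersection. Both claims now follow from \eqref{eq mu}.
\end{proof}

\begin{lemma}\label{lemma area}
Every nonzero integrable holomorphic quadratic differential $q$ on $\Hyp^2$ satisfies $\En(\nu_q)\asymp\|q\|$.
\end{lemma}

\begin{proof}
Write $|q|=\rho^2dA$. If $z\in N(\ell)$, the endpoints of $\ell$ are seen from $z$ under an angle at least $\theta_0$, a universal constant. A trajectory with these endpoints therefore meets a set of geodesic rays from $z$ of angular measure at least $\theta_0$. The trajectories meeting a given ray have transverse measure at most the integral of $\rho$ along the ray. Integrating over the rays,
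$$\theta_0\,m_{\nu_q}(z)\leq\int_{\Hyp^2}\frac{\rho(w)}{\sinh d(z,w)}\,dA(w)~.$$
The integral operator on the right is bounded on $L^2(\Hyp^2)$, by Schur's test with the function $(\mathrm{Im}\,w)^{1/2}$ on the upper half-plane. Indeed,
$$\int_{\Hyp^2}\frac{(\mathrm{Im}\,w)^{1/2}}{\sinh d(z,w)}\,dA(w)=(\mathrm{Im}\,z)^{1/2}\int_0^{\infty}\!\!\int_0^{2\pi}\frac{d\theta\,dr}{(\cosh r-\sinh r\cos\theta)^{1/2}}~,$$
and the inner integral is $O((1+r)e^{-r/2})$. Hence $\En(\nu_q)\lesssim\|q\|$. Likewise $\En(\nu_{-q})\lesssim\|q\|$.

For the converse, consider the pairs formed by a horizontal and a vertical trajectory which meet. They meet exactly once, so the set of these pairs has product measure $\|q\|$. Since $\nu_q$ is diffuse, almost every such pair has four distinct endpoints. These endpoints are linked, because the two trajectories cross once and transversally. So the corresponding geodesics intersect, and their $1$-neighbourhoods share a unit ball. Therefore
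$$\|q\|\lesssim\int m_{\nu_q}m_{\nu_{-q}}\,dA\leq\En(\nu_q)^{1/2}\En(\nu_{-q})^{1/2}\lesssim\En(\nu_q)^{1/2}\|q\|^{1/2}~.\qedhere$$
\end{proof}

\subsection*{Chains of leaves}

Let $\nu$ be a diffuse measured lamination of the upper half-plane. We discard the leaves ending at $\infty$, which have measure zero. Every other leaf $\ell$ spans a bounded open interval $I_\ell\subset\R$, and any two of these intervals are nested or disjoint. Write $\ell\leq\ell'$ if $I_\ell\subseteq I_{\ell'}$. The leaves above a given one are totally ordered. If $\ell_1\leq\ell_2\leq\ell_3$, every path from $\ell_1$ to $\ell_3$ meets $\ell_2$, so
\begin{equation}\label{eq super}
d(\ell_1,\ell_3)\geq d(\ell_1,\ell_2)+d(\ell_2,\ell_3)~.
\end{equation}
A \emph{chain} is a totally ordered Borel set of leaves which contains every leaf lying between two of its elements.

A homeomorphism can bring together leaves which were far apart, and there are too many distant pairs to sum over all of them. We therefore select some pairs. For $\ell\leq\ell'$, set
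$$a(\ell)=\nu\{\ell''\geq\ell:d(\ell,\ell'')\leq1\}~,\qquad\Phi(\ell,\ell')=\int_{\ell\leq\ell''\leq\ell'}\frac{d\nu(\ell'')}{1+d(\ell,\ell'')}~.$$
Given $\Lambda>0$, we call the pair $\ell\leq\ell'$ \emph{$\Lambda$-good} if $\Phi(\ell,\ell')\leq\Lambda a(\ell)$. For fixed $\ell$, the good $\ell'$ form an initial segment of the leaves above $\ell$. By monotone convergence,
\begin{equation}\label{eq good}
\int_{\{\ell':\,(\ell,\ell')\text{ is }\Lambda\text{-good}\}}\frac{d\nu(\ell')}{1+d(\ell,\ell')}\leq\Lambda a(\ell)~.
\end{equation}
The next lemma shows that a logarithmic $\Lambda$ is enough to retain a definite proportion of the pairs in every chain.

\begin{lemma}\label{lemma chain}
Let $\Ch$ be a chain of finite mass $m$, any two leaves of which are at distance at most $D$. Let $\Lambda=16(2+\log(1+D))$. Then the $\Lambda$-good pairs in $\Ch\times\Ch$ have measure at least $m^2/8$.
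\end{lemma}

\begin{proof}
For $\ell\in\Ch$, let $n(\ell)$ be the largest $n$ for which there are leaves $\ell_1<\dots<\ell_n=\ell$ in $\Ch$ with consecutive distances greater than $1$. By \eqref{eq super}, the function $n$ is nondecreasing and at most $1+D$. Let $\Ch_i=\{n=i\}$ and $m_i=\nu(\Ch_i)$. Two leaves in the same block $\Ch_i$ are at distance at most $1$.

Let $\ell\in\Ch_i$ and $\ell'\in\Ch_j$ with $j>i$, and choose $\ell_1<\dots<\ell_j=\ell'$ as above. Then $n(\ell_{i+1})>i$, so $\ell<\ell_{i+1}$, and \eqref{eq super} gives $d(\ell,\ell')\geq j-i-1$. Hence, for every $\ell\in\Ch_i$ and every $\ell'\geq\ell$ in $\Ch$,
$$\Phi(\ell,\ell')\leq\Phi_i:=\sum_{j\geq i}\frac{m_j}{\max\{1,j-i\}}~.$$
Exchanging the order of summation,
$$\sum_i\Phi_i\leq m\,(2+\log(1+D))=\frac{\Lambda m}{16}~.$$
So the blocks with $\Phi_i>\Lambda m_i/4$ have total mass at most $m/4$. Remove them. From each remaining block $\Ch_i$, remove the leaves $\ell$ with $\nu\{\ell'\in\Ch_i:\ell'\geq\ell\}<m_i/4$. These have mass at most $m_i/4$.

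We are left with a set $\Ch'$ of mass at least $m/2$. If $\ell\in\Ch'\cap\Ch_i$, then $a(\ell)\geq m_i/4$, and so $\Phi_i\leq\Lambda a(\ell)$. Thus all pairs $\ell\leq\ell'$ in $\Ch'$ are good, and they have measure at least $\frac12(m/2)^2$.
\end{proof}

\subsection*{Distortion of the energy}

\begin{prop}\label{prop energy}
Let $\nu$ be a diffuse measured lamination, let $\ph$ be quasisymmetric, and put $k=K_q(\ph)$. Then
$$\En(\ph_*\nu)\lesssim k\log(2k)\,\En(\nu)~.$$
\end{prop}

\begin{proof}
We may assume $\ph(\infty)=\infty$. For $z\in\Hyp^2$, let $S_z$ be the set of leaves $\ell$ of $\nu$ such that $\ph\ell$ meets $B(z,1)$. It has finite mass $m_{\ph_*\nu}(z)$. The images of two leaves of $S_z$ are at distance at most $2$. By \eqref{eq Kq geod} and \eqref{eq mu}, the leaves themselves are at distance at most $D=C_0k$, for a universal $C_0$. Let $\Lambda\asymp\log(2k)$ be given by Lemma \ref{lemma chain}.

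For every $x\in\R$, the set $\{\ell\in S_z:x\in\ph(I_\ell)\}$ is a chain, because $B(z,1)$ is connected. Fifteen such chains cover $S_z$. To see this, use an affine map to reduce to $z=i$. A semicircle which meets $B(i,1)$ passes through a point $u+iv$ with $|u|\leq\sinh1$ and $v\geq1/e$. The interval it spans contains $(u-1/e,u)$ or $(u,u+1/e)$, hence a point $j/4$ with $j$ an integer and $|j|\leq7$.

Applying Lemma \ref{lemma chain} to the heaviest of these chains gives
$$m_{\ph_*\nu}(z)^2\lesssim(\nu\times\nu)\big(G\cap(S_z\times S_z)\big)~,$$
where the set $G$ of $\Lambda$-good pairs does not depend on $z$. Now integrate in $z$. Almost every pair of leaves has four distinct endpoints, so Lemma \ref{lemma kernel} and \eqref{eq Kq geod} give
\begin{align*}
\En(\ph_*\nu)&\lesssim\iint_G\mathrm{Area}\big(N(\ph\ell)\cap N(\ph\ell')\big)\,d\nu(\ell)\,d\nu(\ell')\\
&\lesssim k\iint_G\mu(d(\ell,\ell'))\,d\nu(\ell)\,d\nu(\ell')~.
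\end{align*}
By Lemma \ref{lemma kernel}, the pairs with $d(\ell,\ell')\leq1$ contribute $\lesssim\En(\nu)$ to the last integral. For the other pairs, $\mu(d(\ell,\ell'))\lesssim1/(1+d(\ell,\ell'))$. By \eqref{eq good} and Lemma \ref{lemma kernel}, they contribute at most a constant times
$$\Lambda\int a\,d\nu\leq\Lambda\,(\nu\times\nu)\{d(\ell,\ell')\leq1\}\lesssim\Lambda\,\En(\nu)~.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm B}]
The first inequality holds because a $K$-quasiconformal map distorts moduli by a factor at most $K$.

If $\ph$ is the boundary value of a Teichm\"uller map, then \eqref{eq Teich}, Lemma \ref{lemma area} and Proposition \ref{prop energy} give
$$K_e(\ph)\leq\frac{\|q'\|}{\|q\|}\asymp\frac{\En(\ph_*\nu_q)}{\En(\nu_q)}\lesssim K_q(\ph)\log(2K_q(\ph))~.$$
Both $K_e$ and $K_q\leq K_e$ are submultiplicative, hence continuous for $d_U$. By Theorem \ref{thm dense}, the inequality between the outer terms holds for every $\ph$. This proves the theorem when $K_q(\ph)\geq2$. When $K_q(\ph)\leq2$, Theorem \ref{thm ML} and \eqref{eq cr Kq} give
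$$K_e(\ph)\leq K(f_\ph)\leq e^{C(K_q(\ph)-1)}\leq1+C'\log K_q(\ph)~.\qedhere$$
\end{proof}

\section{Extending pseudo-Anosov boundary maps}\label{sec C}

Let $\Gamma$, $\ph$ and $\lambda$ be as in Theorem \ref{thm C}. In this section constants may depend on $\Gamma$ and $\ph$.

\subsection*{The invariant laminations}

By the Nielsen--Thurston theory (see \cite{CB}), there are $\Gamma$-invariant measured laminations $\nu_+$ and $\nu_-$ such that
\begin{equation}\label{eq scaling}
\nu_+(\ph X)=\lambda^{-1}\nu_+(X)~,\qquad\nu_-(\ph X)=\lambda\,\nu_-(X)
\end{equation}
for every Borel set $X$ of geodesics, and such that every geodesic of $\Hyp^2$ crosses a leaf of $\nu_+$ or of $\nu_-$ transversally. In particular, the two laminations have no common leaf. Put $\nu=\nu_++\nu_-$. We write $\nu(Q)$ and $\nu_\pm(Q)$ for the measures of the box of $Q$.

For a geodesic segment $\sigma$, consider the two perpendiculars to $\sigma$ at its ends. Let $U(\sigma)$ be the set of geodesics which separate them and share no endpoint with them. These geodesics all cross $\sigma$. The box of any quadruple $Q$ is $U(\sigma)$ for a segment $\sigma$ of length $\delta(Q^*)$.

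\begin{lemma}\label{lemma box}
There are $r,c>0$ such that $\nu(U(\sigma))\geq c$ for every segment $\sigma$ of length $r$. Moreover, for every quadruple $Q$,
$$1+\nu(Q)\asymp1+M(Q)\asymp1+\Li(Q)~.$$
\end{lemma}

\begin{proof}
For a unit tangent vector $e$, let $\sigma_{e,n}$ be the segment of length $n$ tangent to $e$ at its midpoint. The function $e\mapsto\nu(U(\sigma_{e,n}))$ is $\Gamma$-invariant, and it is lower semicontinuous because boxes are open. It is positive for large $n$, since the geodesic of $e$ crosses a leaf. So the open sets $\{e:\nu(U(\sigma_{e,n}))>1/n\}$ increase with $n$ and cover the compact space $T^1\Hyp^2/\Gamma$. This proves the first claim.

Cutting a segment of length $\delta(Q^*)$ into pieces of length $r$ gives $1+\nu(Q)\gtrsim1+\delta(Q^*)$. The opposite inequality holds because, by cocompactness, the geodesics meeting a unit ball have bounded mass. We conclude by \eqref{eq mu}.
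\end{proof}

\subsection*{Computing the distortion of moduli}

\begin{lemma}\label{lemma Kq}
For $n\geq1$ we have $K_q(\ph^n)\lesssim\lambda^n$.
\end{lemma}

\begin{proof}
We first claim that every quadruple satisfies
\begin{equation}\label{eq product}
\nu_-(Q)\,\nu_+(Q^*)\lesssim1~.
\end{equation}
Suppose that both factors are positive. By \eqref{eq scaling}, we may replace $Q$ by some $\ph^j(Q)$, without changing the product, so that their ratio lies in $[\lambda^{-1},\lambda]$. One of $M(Q)$ and $M(Q^*)$ is at most $1$. By Lemma \ref{lemma box} one factor is bounded, hence both are.

We now bound
$$\frac{M(\ph^nQ)}{M(Q)}=\frac{M(Q^*)}{M(\ph^nQ^*)}=M(\ph^nQ)\,M(Q^*)~.$$
If $M(Q)\geq1$, then $M(\ph^nQ)\lesssim1+\lambda^n\nu(Q)\lesssim\lambda^nM(Q)$. If $M(\ph^nQ^*)\geq1$, then similarly $M(Q^*)\lesssim\lambda^nM(\ph^nQ^*)$. In the remaining case $\nu(Q)$ and $\nu(\ph^nQ^*)$ are bounded, so
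$$\nu_\pm(Q)\lesssim1~,\qquad\nu_-(Q^*)\lesssim1~,\qquad\nu_+(Q^*)\lesssim\lambda^n~.$$
Using \eqref{eq product}, we get
$$M(\ph^nQ)\,M(Q^*)\lesssim\big(1+\lambda^n\nu_-(Q)\big)\big(1+\nu_+(Q^*)\big)\lesssim\lambda^n~.\qedhere$$
\end{proof}

\subsection*{Computing the extremal dilatation}

For $s<t$, let $Q_{s,t}=(-e^s,e^s,e^t,-e^t)$. The next lemma holds for every quasisymmetric homeomorphism.

\begin{lemma}\label{lemma dirichlet}
If $\theta$ is quasisymmetric and $T>0$, then
$$K_e(\theta)\geq\frac{2}{\pi^2T}\iint_{0<s<t<T}\Li(\theta(Q_{s,t}))\,ds\,dt~.$$
\end{lemma}

\begin{proof}
The function $u(z)=\max\{0,\min\{T,\log|z|\}\}$ has Dirichlet integral $\pi T$ on the upper half-plane. If $F$ is a $K$-quasiconformal extension of $\theta$, then $u\circ F^{-1}$ has Dirichlet integral at most $K\pi T$, and continuous boundary values $v=u\circ\theta^{-1}$. The Dirichlet principle and Douglas' formula give
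$$K\pi T\geq\frac1{2\pi}\iint_{\R^2}\frac{(v(x)-v(y))^2}{(x-y)^2}\,dx\,dy~.$$
We have $v=T-\int_0^T\chi_s\,ds$, where $\chi_s$ is the indicator function of the arc $J_s=\theta([-e^s,e^s])$. For $s<t$, the product $(\chi_s(x)-\chi_s(y))(\chi_t(x)-\chi_t(y))$ equals $1$ if one of $x,y$ lies in $J_s$ and the other outside $J_t$, and vanishes otherwise. Its integral against $dx\,dy/(x-y)^2$ is $2\Li(\theta(Q_{s,t}))$. Expanding the square concludes the proof.
\end{proof}

Conjugating $\Gamma$ and $\ph$, we assume from now on that the imaginary axis is a leaf of $\nu_-$.

\begin{lemma}\label{lemma width}
For all $s<t$ we have $\nu_-(Q_{s,t})\gtrsim1/(1+t-s)$.
\end{lemma}

\begin{proof}
Consider triples $(\gamma,h,h')$, where $\gamma$ is a leaf of $\nu_-$ and $h,h'$ are leaves of $\nu_+$ meeting $\gamma$. Let $V$ be the $\nu_+$-mass of the leaves which cross $\gamma$ between $h$ and $h'$. Let $W$ be the $\nu_-$-mass of the geodesics which cross both $h$ and $h'$. We claim that
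\begin{equation}\label{eq VW}
W\gtrsim\frac1{1+V}~.
\end{equation}

Suppose first that $V\leq1$. No leaf of $\nu_-$ crosses $\gamma$, so Lemma \ref{lemma box} bounds the length of the segment of $\gamma$ between $h$ and $h'$. The triples satisfying this length bound form a compact set modulo $\Gamma$. All their intersections are transversal, since the laminations have no common leaf. On this set $W$ is lower semicontinuous. It is positive, being the $\nu_-$-mass of an open neighbourhood of the leaf $\gamma$. Hence $W\gtrsim1$.

In general, let $j\geq0$ be the least integer with $\lambda^{-j}V\leq1$. The map $\ph^j$ preserves crossings and the order of the leaves along $\gamma$, so it changes $(V,W)$ into $(\lambda^{-j}V,\lambda^jW)$. Thus $\lambda^jW\gtrsim1$, which proves \eqref{eq VW}.

Now let $\gamma$ be the imaginary axis. By Lemma \ref{lemma box} there are leaves $h\in U([ie^{s-r},ie^s])$ and $h'\in U([ie^t,ie^{t+r}])$ of $\nu_+$. For this triple $V\lesssim1+t-s$, and every geodesic which crosses both $h$ and $h'$ belongs to the box of $Q_{s,t}$.
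\end{proof}

\begin{proof}[Proof of Theorem \ref{thm C}]
By Lemma \ref{lemma box}, \eqref{eq scaling} and Lemma \ref{lemma width}, there is $c_1>0$ such that
$$1+\Li(\ph^nQ_{s,t})\geq\frac{c_1\lambda^n}{1+t-s}~.$$
For large $n$, put $T=c_1\lambda^n/2-1$. If $0<s<t<T$, the right-hand side is at least $2$, so $\Li(\ph^nQ_{s,t})$ is at least half of it. Lemma \ref{lemma dirichlet} gives
$$K_e(\ph^n)\gtrsim\frac{\lambda^n}T\iint_{0<s<t<T}\frac{ds\,dt}{1+t-s}\gtrsim\lambda^n\log T\gtrsim n\lambda^n~.$$
Combining this with Theorem \ref{thm B} and Lemma \ref{lemma Kq},
$$n\lambda^n\lesssim K_e(\ph^n)\lesssim K_q(\ph^n)\log(2K_q(\ph^n))\lesssim nK_q(\ph^n)\lesssim n\lambda^n~.$$
Hence $K_e(\ph^n)\asymp n\lambda^n$ and $K_q(\ph^n)\asymp\lambda^n$.

A pseudo-Anosov mapping class acts on $(T(\Gamma),d_\Gamma)$ by an isometry which translates a geodesic by $\log\lambda$ (\cite{Bers}). Its $n$-th power therefore moves the base point by $n\log\lambda+O(1)$. This says that $K_\Gamma(\ph^n)\asymp\lambda^{2n}$.

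Finally, $\ncr{\ph^{\pm n}}\lesssim\lambda^n$ by \eqref{eq cr Kq}. The extension $E_{\ph^n}$ is equivariant, so Theorem \ref{thm A} gives
$$\lambda^{2n}\lesssim K(E_{\ph^n})\lesssim(1+\ncr{\ph^n})(1+\ncr{\ph^{-n}})~.$$
Since no $\ph^n$ with $n\geq1$ lies in $\PSL_2(\R)$, we conclude that $\ncr{\ph^n}\asymp\lambda^n$.
\end{proof}

\section{Conclusions}\label{sec concl}

Let $E'$ be a conformally natural quasiconformal extension operator. If $\ph\circ A=A'\circ\ph$ with $A,A'\in\PSL_2(\R)$, then $E'_\ph\circ A=A'\circ E'_\ph$. Hence, whenever $\ph$ conjugates $\Gamma$ to a Fuchsian group,
\begin{equation}\label{eq equivariant}
K_\Gamma(\ph)\leq K(E'_\ph)~.
\end{equation}
The first two corollaries use this inequality in opposite directions.

\begin{proof}[Proof of Corollary \ref{cor D}]
Take $\ph_n=\ph^n$ as in Theorem \ref{thm C}. Then $\log K_q(\ph_n)\asymp\log K_e(\ph_n)\asymp n$. Thus $K_e(\ph_n)\asymp K_q(\ph_n)\log K_q(\ph_n)$, and \eqref{eq equivariant} gives
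$$K(E'_{\ph_n})\gtrsim\lambda^{2n}\asymp K_q(\ph_n)^2\asymp\left(\frac{K_e(\ph_n)}{\log K_e(\ph_n)}\right)^2~.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor E}]
Let $\ph_1,\ph_2$ represent points of $T(\Gamma)$, and put $\ph=\ph_2\ph_1^{-1}$. We apply \eqref{eq equivariant} to the group $\ph_1\Gamma\ph_1^{-1}$ and the operator of Theorem \ref{thm A}. This gives
$$d_\Gamma(\ph_1,\ph_2)\leq\frac12\log\big(C'K_e(\ph)^2\big)=2d_U(\ph_1,\ph_2)+\frac12\log C'~.$$
The two asymptotic formulas follow by taking logarithms in Theorem \ref{thm C}. Every closed oriented hyperbolic surface has a pseudo-Anosov homeomorphism, so the factor $2$ cannot be lowered for any of them.
\end{proof}

We end with the simple earthquake $\ph_\tau$, which is the identity on $x\leq0$ and multiplication by $e^\tau$ on $x>0$.

\begin{proof}[Proof of Corollary \ref{cor F}]
The difference quotients of $\ph_\tau$ lie in $[1,e^\tau]$, so $\ncr{\ph_\tau^{\pm1}}\leq2\tau$. Theorem \ref{thm A} gives $K(E_{\ph_\tau})\lesssim(1+\tau)^2$.

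On the other hand, $Q=(-e^{\tau/2},0,1,\infty)$ has cross-ratio $-e^{-\tau/2}$, and its image has cross-ratio $-e^{\tau/2}$. So $M(Q)=1/M(\ph_\tau(Q))\asymp1+\tau$, and
$$K(E_{\ph_\tau})\geq K_e(\ph_\tau)\geq\frac{M(Q)}{M(\ph_\tau(Q))}\gtrsim(1+\tau)^2~.\qedhere$$
\end{proof}

By comparison, Seppi showed in \cite{Sep2} that the uncorrected minimal Lagrangian extension satisfies $\log K(f_{\ph_\tau})\sim\tau/\sqrt2$ as $\tau\to+\infty$.

\end{document}
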